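\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\dist}{dist}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eq}{\mathrm{eq}}
\numberwithin{equation}{section}

\begin{document}

\title[Hofer--Zehnder conjecture for exact symplectomorphisms]{The Hofer--Zehnder conjecture for exact symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
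\maketitle

\textbf{Abstract:}
We prove the Hofer--Zehnder conjecture for strongly non-degenerate exact symplectomorphisms of Liouville manifolds: the number of periodic points is either infinite or equal to the largest rank of the Floer cohomology of an iterate. At infinity the map may be any contactomorphism which is strict or contact isotopic to the identity. No condition is imposed on the first Chern class or on symplectic cohomology, and the map need not be isotopic to the identity. For degenerate maps we obtain the same statement with an explicit local correction term.
The proof does not use a ring structure to bound the boundary depth. It rests on an inequality between the Krein indices at the two ends of the bars of the barcode, which holds whenever squaring the map creates no new fixed points.

\tableofcontents

\section{Introduction}
\subsection{Main results}

In this paper we show that a strongly non-degenerate exact symplectomorphism of a Liouville manifold has infinitely many periodic points as soon as it has more than Floer theory requires.
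Hofer and Zehnder conjectured such a dichotomy for Hamiltonian diffeomorphisms of closed manifolds in \cite[p.~263]{HZ}, with Franks' theorem \cite{Fr} on $S^2$ as the model. A homological version was proved in \cite{Sh} for monotone manifolds with semisimple quantum cohomology, and then extended to semipositive manifolds with this property in \cite{AL} and to toric manifolds in \cite{BX}; see also \cite{CGG,BSWX}.
For non-Hamiltonian maps, the dichotomy is known on surfaces \cite{Bt,LC,ABF}. The question of what happens in higher dimensions is raised in \cite{ABF} for closed manifolds; see also \cite{ABF2}.
Among open manifolds, the case of $\R^{2n}$ is a conjecture from \cite{Ab}, for which results under conditions on the linear map at infinity were obtained in \cite{Gu,Ma}.

Let $(W^{2n},\lambda)$ be a Liouville manifold. We call a symplectomorphism $\varphi$ of $W$ \textit{exact} if $\varphi^*\lambda-\lambda$ has a compactly supported primitive. Such a map induces a contactomorphism at infinity, and we call $\varphi$ \textit{admissible} if this contactomorphism preserves the contact form or is contact isotopic to the identity. For instance, the composition of any compactly supported exact symplectomorphism with a Hamiltonian diffeomorphism that is homogeneous at infinity is admissible.

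We write $\Per(\varphi)$ for the set of all periodic points and $\HF(\varphi)$ for fixed point Floer cohomology over $\F$. The map $\varphi$ is \textit{strongly non-degenerate} if all fixed points of all its iterates are non-degenerate.

\begin{thm}[Hofer--Zehnder conjecture, the exact case]
\label{main}
Let $\varphi$ be a strongly non-degenerate admissible symplectomorphism of a Liouville manifold. Then either $\varphi$ has infinitely many periodic points, or
\[
\#\Per(\varphi)=\max_{k\geq 1}\ \dim\HF(\varphi^k).
\]
\end{thm}

The groups $\HF(\varphi^k)$ do not change under compactly supported Hamiltonian isotopies of $\varphi$. Thus, within such an isotopy class, the number of periodic points of a strongly non-degenerate map can take at most one finite value.

Degenerate points have to be counted by their local Floer cohomology. Suppose that $\Per(\varphi)$ is finite. We call an integer $l\geq1$ \textit{stable} if $\varphi^l$ fixes every periodic point $x$ and no eigenvalue of $D\varphi^l_x$ is a root of unity other than $1$. Stable integers exist, and their multiples are stable. We normalize the grading of $\HF^*_\loc(\varphi^l,x)$ so that the range of possible degrees is symmetric about zero; see Section~\ref{sec:krein}.

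\begin{definition}
The \textit{homological count} and the \textit{imbalance} of $\varphi$ are
\[
N(\varphi)=\sum_{x\in\Per(\varphi)}\dim\HF_\loc(\varphi^l,x),\qquad
D(\varphi)=\sup_l\sum_{x\in\Per(\varphi)}\sum_{j\in\Z}|j|\,\dim\HF^j_\loc(\varphi^l,x),
\]
where $l$ is stable.
\end{definition}

By \cite{GG}, the number $N(\varphi)$ does not depend on $l$. A point contributes nothing to $D(\varphi)$ if it is strongly non-degenerate, or more generally if its local Floer cohomology is concentrated in the middle degree. This includes all homologically trivial points.

\begin{thm}[The degenerate case]
\label{deg}
Let $\varphi$ be an admissible symplectomorphism of a Liouville manifold with finitely many periodic points. Then there is a stable integer $l$ such that
\[
N(\varphi)-2D(\varphi)\leq\dim\HF(\varphi^l)\leq N(\varphi).
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $\Per(\varphi)$ is finite. For every $k$, the Floer complex of $\varphi^k$ has at most $\#\Per(\varphi)$ generators. Moreover, $N(\varphi)=\#\Per(\varphi)$ and $D(\varphi)=0$, so by Theorem~\ref{deg} this bound on $\dim\HF(\varphi^k)$ is attained.
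\end{proof}

\begin{rmk}
We do not prove the homological conjecture for maps with $D(\varphi)>0$. Nor does the argument apply to closed manifolds: it needs the set of possible barcodes to be finite up to scaling, and recapping destroys this property.
\end{rmk}

Theorem~\ref{deg} is deduced from a statement about a single doubling of the period. If the fixed points are non-degenerate and have distinct actions, each finite bar of the barcode has a lower endpoint $x$ and an upper endpoint $y$, and we call $(x,y)$ a \textit{pair}. We denote the Krein index of a symplectic matrix $B$ by $\kappa(B)$, and Floer cohomology in an action interval $I$ by $\HF^I$.

\begin{thm}
\label{doubling}
Let $\psi$ be admissible and assume that $\Fix(\psi^2)=\Fix(\psi)$. Assume also that these points are non-degenerate for $\psi^2$ and have distinct actions. Then:
\begin{itemize}
\item[(i)] $\dim\HF^{2I}(\psi^2)\geq\dim\HF^{I}(\psi)$ for every interval $I$ whose endpoints are not actions of $\psi$;
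\item[(ii)] we have
\[
\sum_{(x,y)}\big(\kappa(D\psi_x)-\kappa(D\psi_y)-1\big)\geq0,
\]
where the sum runs over the pairs of $\psi$.
\end{itemize}
\end{thm}

Part (i) is a form of the Smith inequality of \cite{Se,SZ}. Both parts come from Seidel's equivariant pair-of-pants product. The use of this product to compare the barcodes of $\psi$ and $\psi^2$ is due to \cite{Sh}, and its effect on the shortest bar was worked out in \cite{CGG}. In those papers the bars grow under iteration until they violate an upper bound supplied by the quantum product. Here we use part (i) only to freeze the barcode. The contradiction then comes from part (ii), because suitable further iterations reverse the signs of the Krein indices.

\subsection{Linear maps and cotangent lifts}

Theorem~\ref{main} gives an explicit dichotomy whenever the isotopy class contains a model with finitely many periodic points. In both statements below, $\eta$ is a compactly supported Hamiltonian diffeomorphism.

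\begin{cor}
Let $A$ be any linear symplectic map of $\R^{2n}$. If $A\circ\eta$ is strongly non-degenerate, then it has exactly one or infinitely many periodic points.
\end{cor}

\begin{proof}
The map $A$ preserves the radial Liouville form and is admissible since the symplectic group is connected. No eigenvalue of $A$ is a root of unity, for otherwise $A\circ\eta$ would have a ray of periodic points. Hence $\HF((A\circ\eta)^k)\cong\HF(A^k)=\F$ for all $k$.
\end{proof}

\begin{cor}
Let $g$ be a diffeomorphism of a closed manifold $Q$ which is isotopic to the identity and has finitely many periodic points, all hyperbolic. Let $\tilde g$ be its lift to $T^*Q$. If $\tilde g\circ\eta$ is strongly non-degenerate, then it has exactly $\#\Per(g)$ or infinitely many periodic points.
\end{cor}

\begin{proof}
The fixed points of $\tilde g^k$ are the fixed points of $g^k$ in the zero section. They are non-degenerate and all have action zero, so the Floer differential vanishes. Thus $\dim\HF((\tilde g\circ\eta)^k)=\#\Fix(g^k)$.
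\end{proof}

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes conventions and states the results that we quote. In Section~\ref{sec:localization} we show that the Floer cohomology of an admissible map can be computed in an action interval for a map of a Liouville domain. Theorem~\ref{doubling} is proved in Section~\ref{sec:doubling}, and Theorem~\ref{deg} in Section~\ref{sec:proof}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Liouville manifolds and exact symplectomorphisms}

Throughout, $W$ is the completion of a connected Liouville domain with contact boundary $(Y,\alpha)$. On the end $Y\times[1,\infty)$ we have $\lambda=r\alpha$, and we write $W_R$ for the compact set bounded by $\{r=R\}$. The end is part of the symplectization $SY=Y\times(0,\infty)$, on which the dilations $\rho_R(y,r)=(y,Rr)$ act. A map or an almost complex structure is \textit{conical} if it is invariant under dilations.

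Let $\varphi^*\lambda-\lambda=dG_\varphi$ with $G_\varphi$ compactly supported. Outside a compact set $\varphi$ preserves the Liouville vector field, so it agrees there with the conical lift $\hat f$ of a contactomorphism $f$ of $Y$. Fixed points of $\hat f$ come in rays. Hence, if the fixed points of $\varphi$ are isolated, then $\hat f$ has none and $\Fix(\varphi)$ is finite.

The \textit{action} of a fixed point $x$ is $\A_\varphi(x)=-G_\varphi(x)$, and $\A_{\varphi^k}(x)=k\A_\varphi(x)$.

By a \textit{perturbation} of $\varphi$ we mean its composition with a compactly supported Hamiltonian diffeomorphism. Iterates and perturbations of admissible maps are admissible, and the $k$th iterate of a perturbation of $\varphi$ is a perturbation of $\varphi^k$. Using a Hamiltonian that is constant near a fixed point $x$, we can change the action of $x$ by any small amount without changing the germ of the map at $x$.

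\subsection{Floer cohomology and its pairs}
\label{sec:floer}

Assume that the fixed points of $\varphi$ are non-degenerate. Choose compatible almost complex structures $J_t$, conical outside a compact set, with $J_t=\varphi_*J_{t+1}$. The complex $\CF(\varphi)$ is spanned over $\F$ by $\Fix(\varphi)$. For generic $J$, its differential counts the finite energy solutions $u\colon\R^2\to W$ of
\begin{equation}
\label{floer}
\partial_su+J_t(u)\,\partial_tu=0,\qquad u(s,t)=\varphi(u(s,t+1)).
\end{equation}
We follow the conventions of \cite{Se}. The differential strictly increases the action, and the energy of a solution equals the increase. For an open interval $I$ whose endpoints are not actions, the fixed points with action in $I$ span a subquotient complex $\CF^I(\varphi)$, with cohomology $\HF^I(\varphi)$.

The $C^0$-bound needed for this construction is Lemma~\ref{confine} below; compare \cite{MU,BCS}. Its proof applies equally to continuation equations with $s$-dependent $J$ and compactly supported Hamiltonian terms. By the usual continuation arguments, $\HF^I(\varphi)$ is therefore independent of $J$, and $\HF(\varphi)$ is invariant under perturbations. In particular, $\HF(\varphi)$ is also defined when the fixed points are merely isolated.

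We use the normal form of \cite{Ba}. Let $(V,d)$ be a complex over $\F$ with a finite basis $X$ whose elements have distinct actions, such that $d$ strictly increases the action. Then there are disjoint subsets $S,T\subset X$, a bijection $\sigma\colon S\to T$, and a basis
\[
e_x=x+(\text{generators of higher action}),\qquad x\in X,
\]
such that $de_x=e_{\sigma(x)}$ for $x\in S$ and $de_x=0$ for $x\notin S$. The \textit{pairs} of $V$ are the $(x,\sigma(x))$ with $x\in S$.

Let $X_I$ be the set of generators with action in $I$. The pairs of the subquotient $V^I$ are the pairs of $V$ contained in $X_I$. Hence
\begin{equation}
\label{count}
\dim H(V^I)=\#X_I-2\,\#\{\text{pairs contained in }X_I\},
\end{equation}
and these dimensions determine the pairs. In particular, the pairs of $\CF(\varphi)$ do not depend on $J$.

If $X$ is $\Z$-graded and $d$ has degree one, then the $e_x$ can be chosen homogeneous. In that case $\deg\sigma(x)=\deg x+1$, and the number of unpaired generators of degree $j$ is $\dim H^j(V)$.

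\subsection{The Krein index and local Floer cohomology}
\label{sec:krein}

The Krein form on the complexification of a symplectic vector space is the Hermitian form $\pm i\omega(\bar v,w)$, with the sign chosen as in \cite{Se}. Let $B$ be a symplectic matrix of size $2\nu$ without eigenvalues $\pm1$. Its \textit{Krein index} $\kappa(B)$ is the signature of the Krein form on the sum of the generalized eigenspaces whose eigenvalues lie on the upper half of the unit circle. It is locally constant and additive under direct sums. For any lift $\tilde B$ to the universal cover,
\begin{equation}
\label{cz}
2\mu(\tilde B)-\mu(\tilde B^2)=\nu-\kappa(B),
\end{equation}
where $\mu$ is the Conley--Zehnder index in the cohomological convention of \cite{Se}.

Suppose that no eigenvalue of $B$ is a root of unity. Let $e^{2\pi i\theta_a}$, with $0<\theta_a<1/2$, be its eigenvalues on the upper half of the unit circle, and let $s_a$ be the signatures of their generalized eigenspaces. Generalized eigenspaces of distinct unit eigenvalues are orthogonal for the Krein form, and conjugate ones have opposite signatures. Therefore
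\begin{equation}
\label{kreinpower}
\kappa(B^k)=\sum_a s_a\,\sgn\sin(2\pi k\theta_a).
\end{equation}

Now let $x$ be an isolated fixed point of $\varphi$. The local Floer complex is generated by the fixed points $x'$ into which $x$ splits under a small non-degenerate perturbation $\psi$. There is a symplectic splitting
\[
D\psi_{x'}=B_0\oplus B_1
\]
in which the spectrum of $B_0$ is close to $1$, and the spectrum of $B_1$ is close to the set of eigenvalues of $D\varphi_x$ other than $1$.

The block $B_1$ contributes the same amount to the Conley--Zehnder index of every $x'$. Write $B_0=\exp Z$, where $Z$ has small spectrum, and lift $B_0$ by the path $\exp(tZ)$. This path has no eigenvalue $1$ for $0<t\leq2$, so $\mu(\tilde B_0^2)=\mu(\tilde B_0)$. By \eqref{cz}, $\mu(\tilde B_0)=\nu-\kappa(B_0)$, where $2\nu$ is the size of $B_0$. Thus
\begin{equation}
\label{degree}
\deg x':=-\kappa(B_0)\in[-\nu,\nu]
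\end{equation}
is the Conley--Zehnder grading shifted by a constant, and the local differential has degree one. This is the grading that we use on $\HF^*_\loc(\varphi,x)$.

We need two facts about local Floer cohomology, for which we refer to \cite{GG}.
\begin{itemize}
\item[\textbf{(L1)}] Suppose that $x$ is the only fixed point of $\varphi$ with action in the closure of $I$, and that its action lies in $I$. Then, for every sufficiently small non-degenerate perturbation $\psi$, the complex $\CF^I(\psi)$ is a local Floer complex of $\varphi$ at $x$.
\item[\textbf{(L2)}] If no eigenvalue of $D\varphi_x$ is a root of unity other than $1$, then $x$ is an isolated fixed point of every $\varphi^k$, and $\dim\HF_\loc(\varphi^k,x)$ is independent of $k$.
\end{itemize}

\subsection{The equivariant pair-of-pants product}

For a complex $C$ over $\F$, we equip $(C\otimes C)[[h]]$ with the differential
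\[
\delta=d\otimes1+1\otimes d+h(1+\tau),
\]
where $\tau$ exchanges the two factors. The next theorem collects the chain-level statements from which Seidel derives his main result. Property (S3) is the non-vanishing result \cite[Proposition 6.7]{Se}; see also the account in \cite{CGG}. No grading is assumed.

\begin{thm}[\cite{Se}]
\label{seidel}
Let $\phi$ be a symplectomorphism of a Liouville domain of dimension $2n$ such that $\phi^*\lambda-\lambda$ has a primitive vanishing near the boundary. Assume that $\phi^2$ has no fixed points on the boundary and that its fixed points are non-degenerate. For suitable auxiliary data there are an $\F[[h]]$-linear differential $d_\eq$ on $\CF(\phi^2)[[h]]$ and an $\F[[h]]$-linear chain map
\[
\wp\colon\big((\CF(\phi)\otimes\CF(\phi))[[h]],\delta\big)\to\big(\CF(\phi^2)[[h]],d_\eq\big)
\]
with the following properties:
\begin{itemize}
\item[\textbf{(S1)}] $d_\eq$ does not decrease the action, and at $h=0$ it is the Floer differential of $\phi^2$;
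\item[\textbf{(S2)}] $\wp(x\otimes y)$ involves only generators of action at least $\A_\phi(x)+\A_\phi(y)$;
\item[\textbf{(S3)}] $\wp(x\otimes x)=h^{n-\kappa(D\phi_x)}x+(\text{generators of action greater than }2\A_\phi(x))$.
\end{itemize}
\end{thm}

\section{Localization to a Liouville domain}
\label{sec:localization}

\subsection{Cutting off at infinity}

An admissible map need not preserve any Liouville domain, so Theorem~\ref{seidel} does not apply to it directly. We modify the map far out on the end. This creates new fixed points, but a bounded action interval does not see them.

\begin{prop}
\label{cutoff}
Let $\psi$ be admissible, with all fixed points of $\psi^2$ non-degenerate. Choose $L>0$ such that $|\A_{\psi^2}|<2L$ on $\Fix(\psi^2)$. Then there is an exact symplectomorphism $\phi$ of $W$ with the following properties for $k=1,2$:
\begin{itemize}
\item[(a)] the restriction of $\phi$ to some $W_{R'}$ containing $\Fix(\phi^2)$ satisfies the hypotheses of Theorem~\ref{seidel};
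\item[(b)] $\phi^k=\psi^k$ near $\Fix(\psi^k)$, with the same actions, and every other fixed point of $\phi^k$ has action of absolute value greater than $3L$;
\item[(c)] $\HF^I(\phi^k)\cong\HF^I(\psi^k)$ for every interval $I\subset(-kL,kL)$ whose endpoints are not actions.
\end{itemize}
\end{prop}

\begin{proof}
Let $f$ be the contactomorphism at infinity. If $f^*\alpha=\alpha$, we take $\phi=\psi$. So assume that $f$ is contact isotopic to the identity.

Let $g$ be the Reeb flow at a positive time so small that $g^2$ has no fixed points. Then $\hat f^{-1}\hat g$ is generated by a Hamiltonian $H_t$ on $SY$ that is homogeneous of degree one in $r$. Choose a function $b(r)$ equal to $0$ for small $r$ and to $1$ for large $r$. Let $\chi$ be the composition of $\hat f$ with the time-one map of $bH_t$. Then $\chi=\hat f$ for small $r$, $\chi=\hat g$ for large $r$, and $\chi^*\lambda-\lambda$ has a compactly supported primitive on $SY$.

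Neither $\hat f^2$ nor $\hat g^2$ has fixed points, so $\Fix(\chi^2)$ is compact. After a generic compactly supported Hamiltonian perturbation of $\chi$, the fixed points of $\chi^2$ are non-degenerate. After a further small perturbation, their actions are non-zero.

For large $R$, set
\[
\psi_R=\psi\circ\big(\rho_R\circ\hat f^{-1}\chi\circ\rho_R^{-1}\big),
\]
where the second factor is extended to $W$ by the identity. The fixed points of $\psi_R^k$ are those of $\psi^k$, together with the images under $\rho_R$ of those of $\chi^k$. The actions of the latter are multiplied by $R$. Hence $\phi=\psi_R$ satisfies (a) and (b) for large $R$.

For (c), fix $k$ and a regular family $J$ for $\psi^k$. On $SY$, choose a family for $\chi^k$ which agrees with the conical part of $J$ for small $r$, and is conical and of contact type for large $r$. Pushing it forward by $\rho_R$ and gluing it to $J$, we obtain a family $J^R$ for $\psi_R^k$. On any given compact set, $(\psi_R^k,J^R)$ equals $(\psi^k,J)$ once $R$ is large.

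Floer trajectories connecting points of $\Fix(\psi^k)$ have energy at most $2kL$. By Lemma~\ref{confine}, they lie in a compact set that does not depend on $R$. For large $R$ they are therefore the same for $(\psi_R^k,J^R)$ as for $(\psi^k,J)$, and they are regular. A small perturbation of $J^R$ making the remaining trajectories regular does not change their count. So the two complexes coincide in the interval $(-kL,kL)$.
\end{proof}

\subsection{Confinement of Floer trajectories}

In the next lemma, $R=\infty$ refers to the unmodified data $(\psi^k,J)$. In that case the proof uses only that the conical map at infinity has no fixed points.

\begin{lemma}
\label{confine}
For every $E>0$ there is $R_1$ such that the following holds for all sufficiently large $R\leq\infty$. Every solution $u$ of \eqref{floer} for $(\psi_R^k,J^R)$ which has energy at most $E$ and is asymptotic to a point of $\Fix(\psi^k)$ maps $\R\times[0,1]$ into $W_{R_1}$.
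\end{lemma}

\begin{proof}
Fix a metric on $W$ which, outside a compact set, is multiplied by $R$ under $\rho_R$. It has bounded geometry. For $t\in[-1,2]$, the metrics $d\lambda(\cdot,J^R_t\cdot)$ are equivalent to it, and all derivatives of $J^R_t$ are bounded, uniformly in $R$.

We first claim that $|du|\leq C$ on $\R\times[0,1]$, with $C$ depending only on $E$. If not, the standard rescaling argument produces a non-constant holomorphic plane of finite area. Its target is $W$ if the bubbling points stay in a compact set, and $\mathbb C^n$ if they escape to infinity. Since the area is finite, there are circles exhausting the plane whose images have length tending to zero. These images bound discs of area tending to zero. The symplectic form is exact, so by Stokes' theorem the plane has zero area, a contradiction.

Suppose now that $r(u(s,t))=R_1$ for some $s\in\R$ and $t\in[0,1]$. The path $u(s,\cdot)|_{[0,1]}$ has length at most $C$ and joins $z=u(s,1)$ to $\psi_R^k(z)$. The function $\sqrt r$ is Lipschitz, so $R_1/2\leq r(z)\leq2R_1$ if $R_1$ is large. If $R$ is large compared with $R_1$, then $\psi_R^k(z)=\hat f^k(z)$. As $\hat f^k$ is conical and has no fixed points,
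\[
\dist\big(z,\hat f^k(z)\big)\geq c\sqrt{r(z)}
\]
for some constant $c>0$. This is impossible once $c\sqrt{R_1/2}>C$.

For such $R_1$, chosen also so that $\Fix(\psi^k)$ lies in the interior of $W_{R_1}$, the connected set $u(\R\times[0,1])$ meets $W_{R_1}$ and avoids its boundary.
\end{proof}

\section{Proof of Theorem \ref{doubling}}
\label{sec:doubling}

\subsection{A triangular basis of the equivariant complex}

Put $X=\Fix(\psi)=\Fix(\psi^2)$, and write $\A=\A_\psi$ and $\kappa(x)=\kappa(D\psi_x)$. Let $L$ and $\phi$ be as in Proposition~\ref{cutoff}, and apply Theorem~\ref{seidel} to $\phi$.

Let $V=\CF^{(-L,L)}(\phi)$. Let $\mathcal E$ be the subquotient of $(\CF(\phi^2)[[h]],d_\eq)$ for the interval $(-2L,2L)$, which is defined by (S1). Both have basis $X$. By Proposition~\ref{cutoff}(c), the pairs of $V$ are those of $\psi$, and the reduction of $\mathcal E$ at $h=0$ computes the filtered Floer cohomology of $\psi^2$.

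Take two generators of $\CF(\phi)$ of action greater than $-L$. By (S2), their product involves only actions greater than $-2L$. If one of the two is not in $X$, then its action exceeds $3L$, and the product involves only actions greater than $2L$. Hence $\wp$ induces a chain map
\[
\wp\colon(V\otimes V)[[h]]\to\mathcal E,
\]
which still satisfies (S2) and (S3). From now on we invert $h$.

Let $S$, $T$, $\sigma$ and $e_x$ be the normal form of $V$. Define
\[
t_x=\begin{cases}
e_x\otimes e_x+h^{-1}e_x\otimes e_{\sigma(x)}&\text{if }x\in S,\\
e_x\otimes e_x&\text{if }x\notin S.
\end{cases}
\]
Clearly $\delta t_x=0$ for $x\notin S$. For $x\in S$ and $y=\sigma(x)$ we have
\begin{align*}
\delta(e_x\otimes e_x)&=e_y\otimes e_x+e_x\otimes e_y,\\
\delta(h^{-1}e_x\otimes e_y)&=h^{-1}e_y\otimes e_y+e_x\otimes e_y+e_y\otimes e_x,
\end{align*}
so $\delta t_x=h^{-1}t_y$.

The element $t_x$ is the sum of $x\otimes x$ and of terms $z\otimes z'$ with $\A(z)+\A(z')>2\A(x)$. By (S2) and (S3),
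\[
\wp(t_x)=h^{n-\kappa(x)}x+(\text{generators of higher action}).
\]
Order $X$ by action, and let $F$ be the matrix over $\F((h))$ with columns $\wp(t_x)$. It is triangular with diagonal entries $h^{n-\kappa(x)}$, hence invertible. Since $\wp$ is a chain map, the matrix $M$ of $d_\eq$ in the basis $X$ is
\begin{equation}
\label{conj}
M=F\,\Sigma\,F^{-1}.
\end{equation}
Here $\Sigma$ has the entry $h^{-1}$ in row $\sigma(x)$ and column $x$ for each $x\in S$, and is zero elsewhere.

\subsection{Ranks and minors}

We write $M_{U,U'}$ for the submatrix of $M$ with rows in $U$ and columns in $U'$. Recall that the entries of $M$ lie in $\F[[h]]$.

To prove (i), note that the three factors in \eqref{conj} are triangular and that $X_I$ is an interval in the ordered set $X$. Therefore
\[
M_{X_I,X_I}=F_{X_I,X_I}\,\Sigma_{X_I,X_I}\,(F_{X_I,X_I})^{-1}.
\]
The rank of this matrix over $\F((h))$ is the number of pairs of $\psi$ contained in $X_I$. Setting $h=0$ cannot increase the rank, and it gives the differential of $\CF^{2I}(\phi^2)$. Now (i) follows from \eqref{count}.

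To prove (ii), note that $\Sigma$ vanishes outside the block $T\times S$. Therefore
\[
M_{T,S}=F_{T,T}\,\Sigma_{T,S}\,(F^{-1})_{S,S}.
\]
The two outer factors are triangular, so
\[
\det M_{T,S}=\prod_{x\in S}h^{n-\kappa(\sigma(x))}\cdot h^{-1}\cdot h^{\kappa(x)-n}
=h^{\sum_{x\in S}(\kappa(x)-\kappa(\sigma(x))-1)}.
\]
This determinant lies in $\F[[h]]$, so the exponent is non-negative. This proves Theorem~\ref{doubling}.

\section{Proof of Theorem \ref{deg}}
\label{sec:proof}

\subsection{Outline of the proof}

We follow an iterate of $\varphi$ through a long but finite sequence of period doublings. By Theorem~\ref{doubling}(i), the rescaled barcode changes monotonically, so it can change only a bounded number of times. We choose the initial iterate so that the elliptic part of every Krein index changes sign at regular intervals along the sequence. We then find two iterates with the same barcode and opposite signs, and add the two inequalities given by Theorem~\ref{doubling}(ii).

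Replace $\varphi$ by a stable iterate. This does not change $N=N(\varphi)$ and does not increase $D(\varphi)$. Every integer is now stable, and
\[
\Per(\varphi)=\Fix(\varphi)=\{x_1,\dots,x_p\}.
\]
Write $D\varphi_{x_a}=U_a\oplus A_a$, where $U_a$ is unipotent and no eigenvalue of $A_a$ is a root of unity. Set $N_a=\dim\HF_\loc(\varphi,x_a)$ and $q=p^2N+1$.

\subsection{Reversing the Krein indices}

\begin{lemma}
\label{flip}
There are positive integers $k$ and $m$ such that
\[
\kappa\big(A_a^{k2^{im}}\big)=(-1)^i\kappa\big(A_a^k\big)\qquad\text{for }1\leq a\leq p\text{ and }0\leq i\leq q.
\]
\end{lemma}

\begin{proof}
Let $\theta=(\theta_1,\dots,\theta_d)\in(\R/\Z)^d$ list the numbers that occur in \eqref{kreinpower} for all the matrices $A_a$. If $d=0$, then all the indices vanish. Otherwise, let $\Gamma$ be the closure of the set of positive multiples of $\theta$. It is a closed subgroup, and we denote its identity component by $\Gamma_0$.

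Each $\theta_b$ is irrational and $\Gamma_0$ has finite index in $\Gamma$, so each coordinate is a non-trivial character of the torus $\Gamma_0$. Hence the points of $\Gamma_0$ with all coordinates non-zero form a non-empty open set. For large $m$, this set contains a point $\xi$ with $(2^m+1)\xi=0$.

The coordinates of $\xi$ are non-zero and have odd order, so $\sin(2\pi\xi_b)\neq0$ for all $b$. Moreover, $2^{im}\xi=(-1)^i\xi$. If $k\theta$ is sufficiently close to $\xi$, then
\[
\sgn\sin(2\pi\,2^{im}k\theta_b)=(-1)^i\sgn\sin(2\pi\xi_b)
\]
for all $b$ and all $0\leq i\leq q$. The lemma now follows from \eqref{kreinpower}.
\end{proof}

Fix such $k$ and $m$, and set $c_a=\kappa(A_a^k)$ and $K=2^{qm+1}$.

\subsection{A non-degenerate perturbation}

We perturb $\varphi^k$ in two steps. First, choose a small perturbation $\psi_0$ which equals $\varphi^k$ near the points $x_a$ and gives them distinct actions. Away from these points, the displacement of $\varphi^{kK}$ is bounded below on compact sets. So, if the perturbation is small enough, $\psi_0^K$ has no other fixed points. Renumber the points so that
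\[
t_0<\A_{\psi_0}(x_1)<t_1<\dots<t_{p-1}<\A_{\psi_0}(x_p)<t_p
\]
for some real numbers $t_a$, and put $I_{ab}=(t_{a-1},t_b)$ for $a\leq b$.

Second, let $\psi$ be a much smaller perturbation of $\psi_0$ whose fixed points are non-degenerate and have distinct actions. They fall into \textit{clusters} $X_1,\dots,X_p$ near $x_1,\dots,x_p$.

\begin{lemma}
If $\psi$ is sufficiently close to $\psi_0$, then $\Fix(\psi^K)=\Fix(\psi)$, and these points are non-degenerate for $\psi^K$.
\end{lemma}

\begin{proof}
The argument is the one used in \cite{GG}. Every fixed point $z$ of $\psi^K$ is close to some $x_a$. In a chart at $x_a$ we have
\[
\psi^K(z)-z=\Big(\sum_{i=0}^{K-1}\int_0^1D\psi^i\big(z+t(\psi(z)-z)\big)\,dt\Big)(\psi(z)-z).
\]
The matrix in parentheses is close to $\sum_{i<K}(D\varphi^k_{x_a})^i$. The latter is invertible, because $D\varphi^k_{x_a}$ has no eigenvalue that is a root of unity other than $1$. Hence $\psi(z)=z$. For the same reason, the second factor in
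\[
D\psi_z^K-\mathrm{Id}=(D\psi_z-\mathrm{Id})\sum_{i<K}D\psi_z^i
\]
is invertible.
\end{proof}

Thus Theorem~\ref{doubling} applies to each of the maps $\psi_j=\psi^{2^j}$ with $1\leq j\leq qm$, and to $\psi$ itself. To have uniform notation, we write $\Psi_j=\psi^{2^j}$ for $0\leq j\leq qm$. Since only finitely many iterates are involved, we may also assume the following.

By (L1), the subquotient of $\CF(\Psi_j)$ spanned by $X_a$ is a local Floer complex of $\varphi^{k2^j}$ at $x_a$. By (L2), its cohomology has dimension $N_a$. Denote its grading \eqref{degree} by $\deg_j$.

At a point $x\in X_a$, the block $B_1$ of $D\Psi_j$ is close to $A_a^{k2^j}$. As $\kappa$ is additive and locally constant, Lemma~\ref{flip} gives
\begin{equation}
\label{kreinsplit}
\kappa\big((D\Psi_{im})_x\big)=-\deg_{im}x+(-1)^ic_a\qquad\text{for }x\in X_a\text{ and }0\leq i\leq q.
\end{equation}

\subsection{Counting the pairs}

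Call a pair of $\Psi_j$ \textit{short} if both of its points lie in the same cluster, and \textit{long} otherwise. For $a<b$, let $n_{ab}(j)$ be the number of pairs $(x,y)$ with $x\in X_a$ and $y\in X_b$. By \eqref{count},
\begin{equation}
\label{windows}
\dim\HF^{2^jI_{ab}}(\Psi_j)=\sum_{a\leq e\leq b}N_e-2\sum_{a\leq e<e'\leq b}n_{ee'}(j).
\end{equation}
By induction on $b-a$, the left-hand sides determine all the numbers $n_{ab}(j)$.

Each left-hand side lies between $0$ and $N$, and it is non-decreasing in $j$ by Theorem~\ref{doubling}(i). Their sum is at most $p^2N<q$. Hence there is an $i$ with $0\leq i<q$ such that none of them changes between $j=im$ and $j=(i+1)m$. So the numbers $n_{ab}$ are the same for these two values of $j$. Put
\[
\ell=\sum_{a<b}n_{ab},\qquad \beta=\sum_{a<b}n_{ab}\,(c_a-c_b).
\]

We now apply Theorem~\ref{doubling}(ii) to $\Psi_j$ for $j=i'm$, where $i'\in\{i,i+1\}$. A short pair $(x,y)$ is a pair of a graded local complex, so $\deg_jy=\deg_jx+1$. By \eqref{kreinsplit}, it contributes zero to the sum. The long pairs therefore satisfy
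\[
\sum_{(x,y)\text{ long}}(\deg_jy-\deg_jx)+(-1)^{i'}\beta-\ell\geq0.
\]

The endpoints of long pairs are distinct generators that are unpaired in their local complexes. In each degree, the number of such unpaired generators is the dimension of the local Floer cohomology. Hence the first sum is at most $D(\varphi)$, and
\[
\ell\leq D(\varphi)+(-1)^{i'}\beta\qquad\text{for }i'=i\text{ and }i'=i+1.
\]
Adding these two inequalities gives $\ell\leq D(\varphi)$.

Finally, let $l=k2^{im}$. The map $\Psi_{im}$ is a perturbation of $\varphi^l$, and the interval $2^{im}I_{1p}$ contains all of its actions. By \eqref{windows},
\[
\dim\HF(\varphi^l)=N-2\ell,
\]
which lies between $N-2D(\varphi)$ and $N$. This proves Theorem~\ref{deg}.

\begin{thebibliography}{BSWX}

\bibitem[Ab]{Ab} A. Abbondandolo, \emph{Morse Theory for Hamiltonian Systems}, Chapman \& Hall/CRC, 2001.

\bibitem[ABF1]{ABF} M. S. Atallah, M. Bator\'eo, B. Ferreira, The number of periodic points of surface symplectic diffeomorphisms, arXiv:2409.14962.

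\bibitem[ABF2]{ABF2} M. S. Atallah, M. Bator\'eo, B. Ferreira, Remarks on periodic points, flux, and the mean index in symplectic dynamics, arXiv:2610.02539.

\bibitem[AL]{AL} M. S. Atallah, H. Lou, On the Hofer--Zehnder conjecture for semipositive symplectic manifolds, preprint, 2023.

\bibitem[BSWX]{BSWX} S. Bai, E. Shelukhin, N. Wilkins, G. Xu, Quantum Steenrod powers and Hamiltonian maps, arXiv:2607.25960.

\bibitem[BX]{BX} S. Bai, G. Xu, Franks' dichotomy for toric manifolds, Hofer--Zehnder conjecture, and pseudo-rotations beyond spheres, preprint, 2023.

\bibitem[Ba]{Ba} S. A. Barannikov, The framed Morse complex and its invariants, \emph{Adv. Soviet Math.} \textbf{21} (1994), 93--115.

\bibitem[Bt]{Bt} M. Bator\'eo, On periodic points of symplectomorphisms on surfaces, arXiv:1608.03249.

\bibitem[BCS]{BCS} F. Bro\'ci\'c, D. Cant, E. Shelukhin, The chord conjecture for conormal bundles, preprint, 2024.

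\bibitem[\c{C}GG]{CGG} E. \c{C}ineli, V. L. Ginzburg, B. Z. G\"urel, Another look at the Hofer--Zehnder conjecture, \emph{J. Fixed Point Theory Appl.} \textbf{24} (2022).

\bibitem[Fr]{Fr} J. Franks, Geodesics on $S^2$ and periodic points of annulus homeomorphisms, \emph{Invent. Math.} \textbf{108} (1992), 403--418.

\bibitem[GG]{GG} V. L. Ginzburg, B. Z. G\"urel, Local Floer homology and the action gap, \emph{J. Symplectic Geom.} \textbf{8} (2010), 323--357.

\bibitem[G\"u]{Gu} B. Z. G\"urel, Periodic orbits of Hamiltonian systems linear and hyperbolic at infinity, \emph{Pacific J. Math.} \textbf{271} (2014), 159--182.

\bibitem[HZ]{HZ} H. Hofer, E. Zehnder, \emph{Symplectic Invariants and Hamiltonian Dynamics}, Birkh\"auser, 1994.

\bibitem[LC]{LC} P. Le Calvez, Conservative surface homeomorphisms with finitely many periodic points, \emph{J. Fixed Point Theory Appl.} \textbf{24} (2022).

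\bibitem[Ma]{Ma} L. Masci, A Poincar\'e--Birkhoff theorem for asymptotically unitary Hamiltonian diffeomorphisms, preprint, 2024.

\bibitem[MU]{MU} W. J. Merry, I. Uljarevi\'c, Maximum principles in symplectic homology, \emph{Israel J. Math.} \textbf{229} (2019), 39--65.

\bibitem[Se]{Se} P. Seidel, The equivariant pair-of-pants product in fixed point Floer cohomology, \emph{Geom. Funct. Anal.} \textbf{25} (2015), 942--1007.

\bibitem[Sh]{Sh} E. Shelukhin, On the Hofer--Zehnder conjecture, \emph{Ann. of Math.} \textbf{195} (2022), 775--839.

\bibitem[SZ]{SZ} E. Shelukhin, J. Zhao, The $\Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology, \emph{J. Symplectic Geom.} \textbf{19} (2021), 1101--1188.

\end{thebibliography}

\end{document}
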